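\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\jx{\langle x\rangle}
\def\loc{\mathrm{loc}}
\def\X{\mathcal X}
\def\D{\mathcal D}
\def\C{\mathcal C}
\def\N{\mathcal N}
\def\S{\mathcal S}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\sech{\operatorname{sech}}
\def\sgn{\operatorname{sgn}}

\begin{document}

\title[Global decay near the $\phi^4$ kink]{Global decay near the $\phi^4$ kink in finite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global dispersive solutions near the kink of the $\phi^4$ equation on the line, without symmetry assumptions. Every small, smooth and localized perturbation can be corrected by four real parameters so that the solution converges to a moving kink at the rate $t^{-1/2}$ in $L^\infty$, with modified scattering. For odd perturbations we prove a dichotomy. The data whose solutions decay like $t^{-1/2}$ with a small constant form a Lipschitz graph of codimension two. Off this graph the rescaled amplitude reaches a fixed size, however small the data.

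The proof first reduces the problem to a flat Klein-Gordon equation, with the internal mode and the threshold resonance solved from infinity. A trilinear commutator estimate then shows that the growth of weighted norms produced at the second harmonic does not return to the threshold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The linearization of a dispersive equation at a soliton may have an internal mode, that is, a localized and time-periodic linear wave. Sigal \cite{Sigal} and Soffer-Weinstein \cite{SW} discovered that the nonlinearity slowly converts such a mode into radiation. L\'eger and Pusateri \cite{LP1} established this mechanism for quadratic Klein-Gordon equations in $3$d. In \cite{LP2} they showed that the profile of the radiation grows to order one near a sphere in frequency space, no matter how small the data are.

In one dimension, waves decay only like $t^{-1/2}$ and cubic terms are long range, so the size of the profile is exactly what has to be controlled. The central example is the $\phi^4$ equation
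\begin{equation}\label{phi4}
\partial_t^2\phi-\partial_x^2\phi=2\phi-2\phi^3,\qquad (t,x)\in\R\times\R,
\end{equation}
with its kink $H(x)=\tanh x$. The linearized operator $L=-\partial_x^2+4-6\sech^2x$ has continuous spectrum $[4,\infty)$ and three special states:
\[
LH'=0,\qquad LY=3Y,\quad Y:=\sqrt{3/2}\,H\sech x,\qquad L\psi=4\psi,\quad \psi:=3H^2-1 .
\]
These are the translation mode, the internal mode and the threshold resonance. In addition, the quadratic term in the equation for the perturbation does not decay at spatial infinity.

\subsection{Known results near the kink}
The kink is orbitally stable \cite{HPW}. Kowalczyk, Martel and Mu\~noz \cite{KMM} proved that small odd perturbations tend to zero on compact sets. For localized odd perturbations of size $\e$, Delort and Masmoudi \cite{DM} obtained decay on the whole line up to times $\e^{-4+}$. Germain and Pusateri \cite{GP} proved global decay and modified scattering for the odd equation projected on the continuous spectrum, in which the internal mode has been deleted.

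Other global results concern different models. For nonlinearities that are flatter at the vacua, see Kopylova-Komech \cite{KK} and Chen-Diebou-Kairzhan-Pusateri \cite{CDKP}. For local stability of moving kinks without a threshold resonance, see Chen-Li-Yang \cite{CLY}. The sine-Gordon kink has no internal mode and its resonance enjoys a null structure; it was treated by L\"uhrmann-Schlag \cite{LS1} and Chen-L\"uhrmann \cite{CL}. Without such a structure a resonance can slow down the decay \cite{LLSS}; see also the long-time result \cite{LS2}.

For \eqref{phi4} itself, the construction of global dispersive solutions near the kink is described in \cite{CDKP} as out of reach. We are not aware of an earlier global decay result, even for a restricted class of nontrivial data.

\subsection{New results: decay in finite codimension}
We prescribe data at $t=1$, of the form
\begin{equation}\label{data}
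\phi(1)=H+u_0+(\alpha_1H+\alpha_2)\sech x,\qquad
\partial_t\phi(1)=u_1+(\alpha_3H+\alpha_4)\sech x .
\end{equation}
For $|\nu|<1$ and $\gamma=(1-\nu^2)^{-1/2}$, the function $\phi^\nu(t,x):=\phi(\gamma(t+\nu x),\gamma(x+\nu t))$ is the same solution seen in a moving frame.

\begin{theorem}\label{main}
For every integer $k\geq0$ there are $N_0,\e_0,c,C>0$ with the following property. Let
\[
\e:=\|\jx^4u_0\|_{H^{N_0}}+\|\jx^4u_1\|_{H^{N_0}}\leq\e_0 .
\]
Then there exist $\alpha\in\R^4$, $\nu\in\R$, $q\in C^1[1,\infty)$ and $b\in L^\infty(-1,1)$, with $|\alpha|+|\nu|+|q(1)|+\|b\|_{L^\infty}\leq C\e$, such that the solution of \eqref{phi4}-\eqref{data} satisfies the following. For all $t\geq1$, the function $u(t,x):=\phi^\nu(t,x)-H(x-q(t))$ obeys
\begin{equation}\label{decay}
\|(u,\partial_tu)\|_{W^{k,\infty}}\leq C\e t^{-1/2},\qquad
\|\jx^{-4}u\|_{L^\infty}\leq C\e t^{-2/3},\qquad |\dot q|\leq C\e t^{-9/8},
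\end{equation}
and, with $v=x/t$ and uniformly in $x$,
\begin{equation}\label{asy}
u=\frac{2}{\sqrt t}\Re\Big[b(v)\exp\Big(-2i\sqrt{t^2-x^2}+6i\sqrt{1-v^2}\,|b(v)|^2\log t\Big)\Big]\mathbf 1_{|x|<t}+O(\e t^{-1/2-c}).
\end{equation}
\end{theorem}

Two of the four parameters are used for the internal mode and two for the resonance. The latter are not needed for odd data, and in that case the result is sharp.

\begin{theorem}\label{odd}
Let $k$ be large. There is $\e_1>0$ such that the following holds after decreasing $\e_0$. Let $(u_0,u_1)$ be odd and as in Theorem \ref{main}, let $\alpha_2=\alpha_4=0$, and put $u=\phi-H$. There is exactly one $(\alpha_1,\alpha_3)$ with $|(\alpha_1,\alpha_3)|\leq\e_1$ for which
\begin{equation}\label{small}
\sup_{t\geq1}\,t^{1/2}\|(u,\partial_tu)(t)\|_{W^{k,\infty}}\leq\e_1 .
\end{equation}
For this value the conclusions of Theorem \ref{main} hold with $\nu=0$ and $q=0$. It is a Lipschitz function of $(u_0,u_1)$ for the $H^1\times L^2$ norm.
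\end{theorem}

\begin{remark}
The constant $\e_1$ does not depend on the size of the data. On the graph, the left-hand side of \eqref{small} is $O(\e)$. Off the graph it exceeds $\e_1$. This is a counterpart for the $\phi^4$ kink of the growth found in \cite{LP2}.
\end{remark}

\begin{remark}
We do not prove asymptotic stability for an open set of data. Theorem \ref{odd} rules out the small constant form of such a statement, but it does not describe the eventual behavior of solutions off the graph. In Theorem \ref{main} we prove that $\alpha$ exists, not that it is unique.
\end{remark}

\subsection{Strategy and notation}
We remove the quadratic term at infinity by Shatah's normal form \cite{Shatah}, and the potential by a Darboux transformation, as in \cite{LS1,LS2}. The new unknown is estimated with the vector field $Z=t\partial_x+x\partial_t$, as in \cite{HN}, with smoothing estimates, as in \cite{GP,LS2}, and by testing with wave packets \cite{IT}. The parameters are chosen so that the internal mode, the velocity of the kink and the profile at zero frequency vanish at a large time. This is analogous to the construction of stable manifolds in \cite{KS}.

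The main difficulty remains after these choices. Long range effects force us to let weighted norms grow, say like $t^\eta$. Because of the resonance this gives a local decay of only $t^{-3/4+\eta}$. The localized quadratic terms then make the weighted norms grow like $t^{2\eta}$, and the estimates do not close. However, the larger growth is created at the second harmonic, whereas local decay is decided near the threshold. We therefore propagate two norms, with rates $t^\eta$ and $t^{2\eta}$. Lemma \ref{comm} shows that the cubic terms do not transfer the larger rate to the smaller one. The center of the kink is controlled by an exact quadratic cancellation; a null structure plays a similar role in \cite{CL}.

We write $\|\cdot\|$ for the $L^2$ norm, $(f,g)=\int fg$, and $\|f\|_{\loc,j}=\|\jx^{-4}f\|_{H^j}$. We set $D=-i\partial_x$, $\omega(\xi)=\sqrt{4+\xi^2}$, $\Lambda=\omega(D)$, $f^+=f$ and $f^-=\bar f$. The Fourier transform is unitary. The function $\chi$ is smooth and even, equals $1$ on $[-1/2,1/2]$, and is supported in $[-1,1]$. A subscript $q$ denotes translation by $q(t)$.

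Parameters are chosen in the order
\[
k\ll K\ll 1/\theta\ll1/\eta\ll N\ll1/\delta .
\]
A derivative count $j$, and the exponent in $R^C$, are bounded in terms of $K$ only. Implicit constants do not depend on $\delta$ or on time.

\section{Preliminaries}

\subsection{Modulation}
By orbital stability \cite{HPW} and the implicit function theorem, a solution with data $\e$-close to $(H,0)$ in $H^1\times L^2$ is global and has the form
\[
\phi=H_q+u,\qquad (u,H_q')=0,\qquad |q(1)|+\|u\|_{H^1}+\|u_t\|+|\dot q|\lesssim\e .
\]
Weighted Sobolev regularity persists. On bounded time intervals, $(q,u)$ depends continuously on the data in these norms. With $z:=(\sqrt3u+iu_t,Y_q)$ we have
\begin{gather}
u_{tt}+L_qu=\ddot qH_q'-\dot q^2H_q''-6H_qu^2-2u^3,\label{equ}\\
\ddot q\big(\tfrac43-(u,H_q'')\big)=(6H_qu^2+2u^3,H_q')+2\dot q(u_t,H_q'')-\dot q^2(u,H_q'''),\label{eqq}\\
\dot z+i\sqrt3z=-i(6H_qu^2+2u^3+\dot q^2H_q'',Y_q)-\dot q(\sqrt3u+iu_t,Y_q').\label{eqz}
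\end{gather}
We put $U=\Lambda u+iu_t$. Then $(\partial_t+i\Lambda)U=iF$, where $F$ is $6H_q'u$ plus the right-hand side of \eqref{equ}.

\subsection{Multilinear and linear estimates}
Let $T_m(f_1,\dots,f_n)$ be the multilinear multiplier with symbol $m$, normalized so that $T_1$ is the product. We write $m\in\S$ if $|\partial^\beta m|\lesssim_\beta\langle\xi_*\rangle^{C_\beta}$ for all $\beta$. Here $\xi_*$ is the second largest of $|\xi_1|,\dots,|\xi_n|$, and $\xi_*=0$ if $n=1$. This class is stable under differentiation, products and composition of operators.

\begin{lemma}\label{multi}
For $m\in\S$ there is $K_0$ such that, for all integers $s\geq0$,
\begin{gather*}
\|T_m(f_1,\dots,f_n)\|_{H^s}\lesssim\sum_l\|f_l\|_{H^s}\prod_{i\neq l}\|f_i\|_{W^{K_0,\infty}},\\
\|T_m(f_1,\dots,f_n)\|_{H^s}\lesssim\|f_1\|_{H^s}\prod_{i>1}\|f_i\|_{W^{K_0+s,\infty}},\qquad
\|T_m(f_1,\dots,f_n)\|_{W^{s,\infty}}\lesssim\prod_i\|f_i\|_{W^{K_0+s,\infty}}.
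\end{gather*}
The same bounds hold with weights $\jx^a$ on the left and $\jx^{a_i}$ on the $f_i$, if $a\leq\sum a_i$. The number $K_0$ depends on the weights but not on $s$.
\end{lemma}

\begin{proof}
Split $m$ smoothly into unit cubes centered at $\kappa\in\mathbb Z^n$. Each piece has a kernel bounded by $\langle\kappa_*\rangle^{C_A}\langle y\rangle^{-A}$ for every $A$, and $\kappa_*\leq\max_{i>1}|\kappa_i|$. The unit frequency pieces of $f_i$ are $O(\langle\kappa_i\rangle^{-K_0}\|f_i\|_{W^{K_0,\infty}})$ in $L^\infty$, and those of $f_1$ are square summable in $L^2$. For fixed $\kappa_2,\dots,\kappa_n$ the outputs are almost orthogonal in $\kappa_1$. Summing gives the bounds; for the first one, choose as $f_1$ the input of largest frequency. The decay of the kernels allows us to move weights. Orthogonality is preserved after replacing $\jx^a$ by a comparable weight with compactly supported Fourier transform.
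\end{proof}

We will use three identities, which are immediate on the Fourier side:
\begin{gather}
T_m(H_qf_1,f_2,\dots)-H_qT_m(f_1,f_2,\dots)=T_{m'}(H_q',f_1,f_2,\dots),\label{Hcomm}\\
xT_m(\dots,f_l,\dots)=T_m(\dots,xf_l,\dots)+T_{i\partial_lm}(\dots,f_l,\dots),\label{xcomm}\\
ZT_m(f_1,\dots,f_n)=\sum_l\big[T_m(\dots,Zf_l,\dots)+T_{i\partial_lm}(\dots,\partial_tf_l,\dots)\big].\label{Zcomm}
\end{gather}
Here $m'=-i\int_0^1(\partial_1m)(\xi_1+s\xi_0,\xi_2,\dots)\,ds\in\S$. The identity \eqref{Hcomm} also holds for $\Lambda$, again with $m'\in\S$.

\begin{lemma}\label{smooth}
Let $(\partial_t+i\Lambda)V=\partial_xF_0+F_1$ on $I=[t_0,t_1]$, and put $\mathcal F=\|\jx F_0\|_{L^2(I;H^1)}+\|F_1\|_{L^1(I;L^2)}$. Then $\sup_I\|V\|\leq\|V(t_0)\|+C\mathcal F$ and
\[
\|\jx^{-1}\Lambda^{-1}\partial_xV\|_{L^2(I;L^2)}+(1+|I|)^{-1/4}\|\jx^{-1}V\|_{L^2(I;L^2)}\lesssim\|V(t_0)\|+\mathcal F .
\]
\end{lemma}

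\begin{proof}
The change of variables $\tau=\omega(\xi)$ and Plancherel's theorem give
\[
\big\||\omega'(D)|^{1/2}e^{-it\Lambda}g\big\|_{L^\infty_xL^2_t}\lesssim\|g\|.
\]
The dual estimate gives the bound on $\sup_I\|V\|$. The same inequality, with Bernstein's inequality for $|\xi|\leq(1+|I|)^{-1/2}$, gives the local bounds for free solutions. Minkowski's inequality then handles $F_1$.

For $F_0$ we take the Fourier-Laplace transform in time. It suffices to show $\|\jx^{-1}\partial_x(\Lambda-\tau)^{-1}g\|\lesssim\|\jx g\|_{H^1}$, uniformly for $\Im\tau>0$. This is clear if $\Re\tau\leq0$. Otherwise write $(\Lambda-\tau)^{-1}=2\Lambda(\Lambda^2-\tau^2)^{-1}-(\Lambda+\tau)^{-1}$, and note that the kernel of $\partial_x(\Lambda^2-\tau^2)^{-1}$ is bounded by $1/2$.
\end{proof}

\begin{lemma}\label{stat}
Let $t,R\geq1$, and let $\hat f$ be supported in $[-R,R]$. For $|x|<t$ define $\xi_0$ by $\omega'(\xi_0)=x/t$. Then
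\begin{equation}\label{stat1}
e^{-it\Lambda}f(x)=\frac{e^{-i\pi/4}\hat f(\xi_0)}{\sqrt{t\omega''(\xi_0)}}e^{-2i\sqrt{t^2-x^2}}\mathbf 1_{|x|<t}+O\big(R^Ct^{-3/4}\|\hat f\|_{H^1}\big).
\end{equation}
Moreover, for $|\xi|\leq R$ and $s=(x-t\omega'(\xi))/\sqrt t$,
\begin{equation}\label{stat2}
e^{-it\Lambda}f(x)=\frac{e^{-i\pi/4}\hat f(\xi)}{\sqrt{t\omega''(\xi)}}e^{i(\xi x-t\omega(\xi))+is^2/(2\omega''(\xi))}+O\big(R^Ct^{-3/4}\langle s\rangle^3\|\hat f\|_{H^1}\big).
\end{equation}
\end{lemma}

\begin{proof}
If there is no stationary point with $|\xi_0|\leq2R$, integrate by parts once. Otherwise write $\hat f=\hat f(\xi_0)\chi(\cdot/8R)+g$. Stationary phase applies to the first term. Since $g(\xi_0)=0$, the region $|\xi-\xi_0|\leq t^{-1/2}$ contributes $O(t^{-3/4}\|g'\|)$. Outside it we integrate by parts and use the inequalities of Hardy and Cauchy-Schwarz, which gives $O(R^Ct^{-3/4}\|g'\|)$.

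The estimate \eqref{stat2} follows directly from \eqref{stat1} when $|s|\geq R^{-C}t^{1/12}$. Otherwise $|\xi_0-\xi|\lesssim R^3|s|t^{-1/2}$. We then expand the phase to second order and use $H^1\subset C^{1/2}$.
\end{proof}

\subsection{Reduction to a flat equation}
The operator $\D=(\partial_x+H)(\partial_x+2H)=\partial_x^2+3H\partial_x+2$ satisfies
\begin{equation}\label{darboux}
\D L=\Lambda^2\D,\qquad \D\D^*=(1-\partial_x^2)\Lambda^2,\qquad
\D^*(1-\partial_x^2)^{-1}\Lambda^{-2}\D=1-P_d .
\end{equation}
Here $P_d$ is the orthogonal projection on $\ker\D=\mathrm{span}(H',Y)$. Indeed, with $D_l=\partial_x+lH$, one has $L=D_2^*D_2$, $D_2D_2^*=D_1^*D_1+3$ and $D_1D_1^*=1-\partial_x^2$. We also let
\[
\mathcal P=(2+\partial_x^2-3H_q\partial_x)(1-\partial_x^2)^{-1}.
\]

A \emph{far term} of degree $n$ is an expression $H_q^lT_m(U^{\iota_1},\dots,U^{\iota_n})$ with $l\in\{0,1\}$ and $m\in\S$. A \emph{near term} is an expression
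\[
c(t)\,T_m(g^1_q,\dots,g^l_q,U^{\iota_1},\dots,U^{\iota_n}),\qquad l\geq1,\ n\geq0,\ m\in\S,
\]
where the $g^i$ are fixed Schwartz functions and $c$ is a monomial in the derivatives of $q$. Its degree is $n+\deg c$. By Lemma \ref{multi}, near terms are localized, and each of their factors $U$ may be measured in a local norm. By \eqref{Hcomm} and $H^2=1-H'$, sums of far and near terms are stable under composition. Modulo near terms, one computes with them as if $H_q$ were a constant $\pm1$.

\begin{lemma}\label{NF}
There is an unknown $W$ that solves $(\partial_t+i\Lambda)W=iG$, with $G=\C+S+E$, and has the following properties. All sums are finite.
\begin{itemize}
\item[(i)] $\C$ is a sum of terms $H_q^lT_m(W^{\iota_1},W^{\iota_2},W^{\iota_3})$ with $m\in\S$. The function $S$ is a sum of near terms of degree $\geq2$, involving at most three derivatives of $q$. The function $E$ is a sum of far terms of degree $\geq4$.
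\item[(ii)] $W=\Lambda^{-1}\D_qu+i\Lambda^{-2}\D_qu_t+{}$ far and near terms of degree $\geq2$.
\item[(iii)] $U=\mathcal PW+\mathcal LW+3^{-1/2}(\Re z)\Lambda Y_q+i(\Im z)Y_q+\mathcal R$. Here $\mathcal LW$ is a sum of near terms linear in $W,\bar W$, with $c=1$. The remainder $\mathcal R$ is a sum of far and near terms $X$ of degree $\geq2$, and of terms $(X,g_q)\tilde g_q$ with $g,\tilde g$ Schwartz.
\item[(iv)] For $\sigma=\pm1$, the sum of $\sigma^lm(\iota_1\xi,\iota_2\xi,\iota_3\xi)$ over the terms of $\C$ with $\iota_1+\iota_2+\iota_3=1$ equals $3/(\omega(\xi)(1+\xi^2))$.
\end{itemize}
If $\phi$ is odd, then $q=0$ and $W$ is odd.
\end{lemma}

\begin{proof}
Write $\omega_l=\omega(\xi_l)$ and $\Omega=\iota_1\omega_1+\iota_2\omega_2$, and let
\[
B=\sum_{\iota_1,\iota_2}T_\beta(U^{\iota_1},U^{\iota_2}),\qquad
\beta=\frac1{4\omega_1\omega_2\Delta},\qquad \Delta=\omega(\xi_1+\xi_2)^2-\Omega^2 .
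\]
If $\iota_l\xi_l=2\sinh\vartheta_l$, then $\Delta=-4-8\iota_1\iota_2\cosh(\vartheta_1-\vartheta_2)$. Hence $|\Delta|\gtrsim\max\omega_l/\min\omega_l$. All derivatives of $\Delta$ are $O(\max\omega_l)$, so $(1+\xi_1^2+\xi_2^2)\beta\in\S$. The equation for $U$ gives
\begin{equation}\label{boxB}
(\partial_t^2+\Lambda^2)B=u^2+2\sum T_{\iota_1\Omega\beta}(F,U^{\iota_2})+2\partial_t\sum T_{i\iota_1\beta}(F,U^{\iota_2}).
\end{equation}
Define
\[
\tilde u=u+6H_qB,\qquad w=\Lambda^{-2}\D_q\tilde u,\qquad W=\Lambda w+iw_t .
\]
Then (ii) and the parity statement hold, and by \eqref{darboux}
\[
G=\Lambda^{-2}\D_q(\partial_t^2+L_q)\tilde u+\Lambda^{-2}[\partial_t^2,\D_q]\tilde u .
\]
This is a sum of far and near terms, since $\beta$ gains two derivatives. The term $\ddot qH_q'$ in \eqref{equ} is annihilated by $\D_q$, and the far quadratic terms cancel by \eqref{boxB}.

To define $\C$, replace $U$ by $\mathcal PW$ in the far cubic terms, move $H_q$ to the left, and discard near terms. By (ii) and the identity $(2+\partial_x^2)^2-9\partial_x^2=(1-\partial_x^2)\Lambda^2$, the difference $\mathcal PW-U$ consists of near terms and of far terms of degree $\geq2$. This proves (i).

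For (iii), apply the last identity in \eqref{darboux} to $\tilde u$ and $\tilde u_t$. Then use \eqref{Hcomm}, together with $(u,H_q')=0$ and $(u_t,H_q')=\dot q(u,H_q'')$.

For (iv) we may set $H_q=\sigma$ and take $u=ae^{i(\xi x-\omega t)}+\mathrm{c.c.}$ Consider the harmonic $e^{i(\xi x-\omega t)}$ in the last two terms of \eqref{boxB}. If $F$ has time frequency $\tau$, then $\omega=\tau+\iota_2\omega_2$, and the symbol is
\[
2\sum_{\iota_1}\iota_1(\Omega+\omega)\beta=\frac1{\omega_2(\tau^2-\omega_1^2)}.
\]
So these terms equal $-2u(\partial_t^2+\Lambda^2)^{-1}F$ on this harmonic. The cubic part of $(\partial_t^2+\Lambda^2)\tilde u$ is therefore $-2u^3+72u(\partial_t^2+\Lambda^2)^{-1}u^2$ there, with coefficient $(-6+36-6)|a|^2a=24|a|^2a$. To leading order, $W=2\omega^{-1}(2-\xi^2+3i\sigma\xi)ae^{i(\xi x-\omega t)}$, so $|W|^2=4(1+\xi^2)|a|^2$. The resonant part of $G$ is $12\omega^{-1}|a|^2W$, which gives (iv).
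\end{proof}

\subsection{The a priori estimate}
Let $f=e^{it\Lambda}W$ and $V=ZW$. With suprema over $1\leq t\leq T$, define
\begin{align*}
\X_1(T)&=\sup\big[t^{-\eta}\|W\|_{H^N}+t^{-\eta}\|\chi(D)V\|+t^{-2\eta}\|V\|\big],\\
\X_2(T)&=\sup\big[t^{1/4-\eta}|\hat f(t,0)|+t^{4/5}|z|+t^{9/8}|\dot q|\big],\\
\X_3(T)&=\sup\big[t^{-\eta}\|U\|_{H^N}+t^{1/2}\big(\|U\|_{L^\infty}+\|W\|_{W^{K,\infty}}\big)+t^{3/4-\eta}\|U\|_{\loc,0}+t^{-1/3}\|ZU\|\big].
\end{align*}
Let $\X=\X_1+\X_2+\X_3$, and put
\[
\Xi(t)=\big(z(t),\hat f(t,0),\dot q(t)\big)\in\R^5,\qquad d=\|\jx(\phi-H,\phi_t)(1)\|_{H^{N+1}\times H^N}.
\]
Then $\X(1)\lesssim d$.

\begin{proposition}\label{apriori}
Assume $d\leq\delta$ and $\X(T)\leq\delta$. Then:
\begin{itemize}
\item[(a)] $\X_1(T)\lesssim d+\delta^2$.
\item[(b)] $\X_3(T)\lesssim\X_1(T)+\X_2(T)+\delta^2$.
\item[(c)] If $\Xi(T)=0$, then $\X_2(T)\lesssim\X_1(T)+\delta^2$ and $|\Xi(1)|\lesssim\delta^{11/10}$.
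\item[(d)] If $\X(T)\leq\delta$ for all $T$, then \eqref{decay} and \eqref{asy} hold with $\delta$ in place of $\e$, and $\|b\|_{L^\infty}\lesssim\delta$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} using Proposition \ref{apriori}]
Take $N_0=N+3$. Let $\mathbf a=(\alpha,\nu)$ with $|\mathbf a|\leq C_1\e$, where $C_1$ is large, and let $\delta=C_1^2\e$. We apply the constructions above to $\phi^\nu$.

\smallskip\noindent{\bf Step 1: The data of $\phi^\nu$.}
The function $h=\phi-H$ solves $(\partial_t^2+\Lambda^2)h=6H'h-6Hh^2-2h^3$. Suppose $|t_0-1|\leq\langle x_0\rangle/4$. On the domain of dependence of a unit interval around $(t_0,x_0)$ we have $\jx\approx\langle x_0\rangle$. There the data are $O(C_1\e\langle x_0\rangle^{-4})$ and $\langle x_0\rangle H'$ is bounded. The local energy inequality and Gronwall's lemma give
\[
|\partial_{t,x}^\beta h|\lesssim C_1\e\jx^{-4}\qquad\text{for }|t-1|\leq\jx/4,\quad|\beta|\leq N+2 .
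\]
By the mean value theorem,
\[
(\phi^\nu,\phi^\nu_t)(1)=(\phi,\phi_t)(1)+\nu(H',H')+O(C_1^2\e^2)\quad\text{in }\jx^{-1}(H^{N+1}\times H^N).
\]
These data are continuous in $\mathbf a$ by dominated convergence, and $d\lesssim C_1\e$.

Since $\D^*1=\psi$, the linear part of $\hat f(1,0)$ is a nonzero multiple of $(2u+iu_t,\psi)$. Moreover $(H',Y)=(H',\psi)=0$ and $(\sech,\psi)=\pi/2$. Therefore
\begin{equation}\label{Xi1}
\Xi(1)=\mathcal M\mathbf a+O(\e)+O(C_1^2\e^2),
\end{equation}
where the $O(\e)$ term does not depend on $\mathbf a$. The components of $\mathcal M\mathbf a$ are nonzero multiples of $\sqrt3\alpha_1+i\alpha_3$, of $2\alpha_2+i\alpha_4$, and of $\nu+\frac34\alpha_4\int\sech^3$. So $\mathcal M$ is invertible.

\smallskip\noindent{\bf Step 2: A degree argument.}
The set $\mathcal O=\{(\mathbf a,T):|\mathbf a|<C_1\e,\ \X(T)<\delta\}$ is open in $\R^5\times[1,\infty)$. Suppose $\Xi(T)=0$ at a point of its closure. Then (a), (b) and (c) give $\X(T)\lesssim C_1\e+\delta^2$, so $\X(T)<\delta$. Also (c) and \eqref{Xi1} give $|\mathbf a|\lesssim\e+\delta^{11/10}$, so $|\mathbf a|<C_1\e$. Thus $\Xi$ does not vanish on the relative boundary of $\mathcal O$.

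By the general homotopy invariance of the degree \cite{LerS}, the degree at $0$ of $\mathbf a\mapsto\Xi(T)$ on the slice $\mathcal O_T$ does not depend on $T$. The slice $\mathcal O_1$ is the whole ball, and there the degree is $\pm1$ by \eqref{Xi1}. Hence every $\mathcal O_T$ contains a point $\mathbf a_T$. Let $\mathbf a$ be a limit point as $T\to\infty$. By continuity on bounded time intervals, its solution satisfies $\X(T)\leq\delta$ for all $T$, and (d) applies.
\end{proof}

Sections \ref{secloc}--\ref{secdisc} prove Proposition \ref{apriori}. We assume its hypotheses, work on $[1,T]$, and write
\[
\e_*:=\X_1(T)+\X_2(T)+\delta^2\lesssim\delta .
\]
Note that $|q|\lesssim\delta$, so local norms may be centered at $0$ or at $q$.

\section{Local estimates}\label{secloc}

\subsection{First consequences of the a priori bounds}
Interpolation with the $H^N$ norm gives, for $X=U$,
\begin{equation}\label{rough}
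\|X\|_{W^{j,\infty}}\lesssim\delta t^{-1/2+\eta},\qquad\|X\|_{\loc,j}\lesssim\delta t^{-3/4+2\eta}.
\end{equation}
Using \eqref{equ}, \eqref{eqq} and their time derivatives, we get $|q^{(l)}|\lesssim\delta^2t^{-3/2+4\eta}$ for $l=2,3,4$, and \eqref{rough} for $\partial_tU$. By Lemma \ref{NF}(ii), \eqref{rough} also holds for $W$ and $\partial_tW$.

Next, $x\partial_tU=ZU-t\partial_xU$ and $\|xF\|\lesssim\delta+\delta\|xU\|$. Hence $\|xU\|\lesssim\delta t^{1+\eta}$, and the same holds for $W$. Lemma \ref{multi} now yields
\begin{equation}\label{table}
\begin{gathered}
\|\C\|_{H^N}\lesssim\delta^3t^{-1+\eta},\qquad\|E\|_{H^N}\lesssim\delta^4t^{-3/2+4\eta},\qquad\|\jx S\|_{H^N}\lesssim\delta^2t^{-3/4+3\eta},\\
\|\jx S\|+\|\jx\partial_tS\|+\|G\|_{L^\infty}+t^{1/2}\|E\|_{L^\infty}\lesssim\delta^2t^{-3/2+4\eta},\qquad\|\jx G\|\lesssim\delta^2t^\eta,\\
\|\mathcal R\|_{H^N}\lesssim\delta^2t^\eta,\qquad\|\mathcal R\|_{W^{j,\infty}}\lesssim\delta^2t^{-1+2\eta},\qquad\|\mathcal R\|_{\loc,j}\lesssim\delta^2t^{-5/4+3\eta}.
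\end{gathered}
\end{equation}
For $\C$ we used the sharp bound on $\|W\|_{W^{K,\infty}}$. For $S$ in $H^N$, at least one factor is local or is a derivative of $q$.

We apply $Z$ using \eqref{Zcomm}. The factor $ZH_q=(t-x\dot q)H_q'$ produces $O(t)$ times a near term. Thus
\begin{equation}\label{Zterms}
\|ZE\|\lesssim\delta^4t^{-7/6+3\eta},\qquad\|Z\mathcal R\|\lesssim\delta^2,\qquad\|Z\C-\N V\|\lesssim\delta^3t^{-1+\eta}.
\end{equation}
Here $\N$ is the linearization of $\C$ at $W$. It is a sum of real-linear operators $g\mapsto H_q^lT_m(W^{\iota_1},W^{\iota_2},g^{\iota_3})$, and $\|\N g\|\lesssim\delta^2t^{-1}\|g\|$.

Since $[x,\Lambda]=\Lambda^{-1}\partial_x$, we have $(\partial_t+i\Lambda)V=iZG+\Lambda^{-1}\partial_xG$. Therefore
\begin{equation}\label{eqV}
(\partial_t+i\Lambda)V=it\partial_xS+i\N V+O_{L^2}(\delta^2t^{-1+\eta}).
\end{equation}
The operator $J=e^{-it\Lambda}xe^{it\Lambda}=x-t\omega'(D)$ satisfies $\Lambda JW=iV+xG-\Lambda^{-1}\partial_xW$. Hence
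\begin{equation}\label{fH1}
\|JW\|+\|\hat f\|_{H^1}\lesssim(\X_1+\delta^2)t^{2\eta},\qquad
\|\chi\hat f\|_{H^1}+\|\chi\partial_\xi\hat f\|\lesssim(\X_1+\delta^2)t^\eta .
\end{equation}

\subsection{The solution near the kink}
Define
\[
\zeta(t)=(\chi(D)W)(t,0),\qquad\varrho(t)=\|\jx^{-2}\partial_xW\|+\e_*t^{-9/8}.
\]

\begin{lemma}\label{local}
We have $|\zeta|\lesssim\e_*t^{-3/4+\eta}$ and $|\dot\zeta+2i\zeta|\lesssim\varrho\lesssim\e_*t^{-1+2\eta}$. There are fixed functions $\Theta^l$, bounded with all their derivatives, such that
\begin{equation}\label{Uloc}
U=\zeta\Theta^1_q+\bar\zeta\Theta^2_q+z\Theta^3_q+\bar z\Theta^4_q+r,\qquad
\|r\|_{\loc,0}\lesssim\varrho,\quad\|r\|_{\loc,j}\lesssim\varrho^{1-\eta}(\e_*t^\eta)^\eta .
\end{equation}
Moreover, with $\mu_2=\zeta^2$, $\mu_0=|\zeta|^2$, $\mu_{-2}=\bar\zeta^2$ and fixed Schwartz functions $g^n$,
\begin{equation}\label{Sloc}
\Big\|\jx\Big(S-\sum_n\mu_ng^n_q\Big)\Big\|_{H^1}\lesssim\delta^2t^{-31/20+\eta},\qquad\|\jx S\|_{H^1}\lesssim\delta^2t^{-3/2+2\eta}.
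\end{equation}
Finally, for all $\tau\geq1$,
\begin{equation}\label{rhoint}
\int_{[\tau,2\tau]\cap[1,T]}\varrho\,dt\lesssim\delta\tau^{-1/8}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\zeta$ follows from \eqref{stat1} for $\chi\hat f$ at $x=0$, and from \eqref{fH1}. Since $t\partial_xW=V-x\partial_tW$,
\begin{equation}\label{dxW}
\|\jx^{-2}\partial_xW\|\leq t^{-1}\|\jx^{-1}V\|+t^{-1}\|\jx^{-1}\partial_tW\|,
\end{equation}
which gives the bound on $\varrho$. The symbol $(\omega-2)\chi$ is divisible by $\xi$. With \eqref{table}, this gives $|\dot\zeta+2i\zeta|\lesssim\varrho$.

The kernel of $\chi(D)$ has integral one, so $\|W-\zeta\|_{\loc,0}\lesssim\varrho$. Inserting this in Lemma \ref{NF}(iii) gives \eqref{Uloc}; the last bound there follows by interpolation with $H^N$. In particular $\|r\|_{\loc,j}\lesssim\delta t^{-1+3\eta}$, so the last three terms of \eqref{Uloc} are $O(\delta t^{-4/5})$ locally.

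The terms of $S$ that are at least cubic in $U$, or contain a derivative of $q$, are $O(\delta^2t^{-15/8+2\eta})$. In the remaining terms we substitute \eqref{Uloc} and obtain \eqref{Sloc}.

By \eqref{eqV}, \eqref{Sloc} and Lemma \ref{smooth}, the $L^2_tL^2_x$ norm of $\jx^{-1}V$ on $[\tau,2\tau]\cap[1,T]$ is $O(\delta\tau^{1/4+2\eta})$. The last term in \eqref{dxW} is $O(\delta t^{-3/2+\eta})$ by \eqref{rough}. Now \eqref{rhoint} follows from the Cauchy-Schwarz inequality.
\end{proof}

\section{Trilinear estimates and weighted norms}

The following lemma separates the two growth rates in $\X_1$.

\begin{lemma}\label{comm}
For $1\leq\tau\leq t_1\leq t_2\leq\min(2\tau,T)$,
\[
\Big\|\int_{t_1}^{t_2}e^{it\Lambda}[\chi(D),\N]V\,dt\Big\|\lesssim\delta^3\tau^{-\theta/2}.
\]
\end{lemma}

\begin{proof}
Let $R=\tau^\theta$. We call a symbol \emph{admissible} if it is supported in $|\xi|\lesssim R$ and its derivatives are $O(R^{C_\beta})$. The corresponding operator satisfies H\"older's inequality, also with weights, with a constant $R^C$. By Bernstein's inequality, any of its inputs may be placed in $L^2$ at the same cost.

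\smallskip\noindent{\bf Step 1: Reductions.}
The commutator $[\chi(D),H_q]$ produces near terms, which are $O(\delta^3\tau^{-3/2+6\eta})$ in $L^2$. The frequencies $\geq R/2$ of $W$ are $O(\delta\tau^{-2})$ in $W^{j,\infty}$, by the $H^N$ bound. Both contributions are acceptable. It remains to treat
\[
H_q^lT_{M\Delta\chi}(W^{\iota_1},W^{\iota_2},V^{\iota_3}),\qquad
\Delta\chi=\chi(\xi_4)-\chi(\xi_3),\quad\xi_4=\xi_1+\xi_2+\xi_3,
\]
with $M$ admissible. Put $p_l=\iota_l\xi_l$ and
\[
\ell_1=p_1-p_2,\qquad\ell_2=p_1-p_3,\qquad\Phi=\omega(\xi_4)-\sum_{l\leq3}\iota_l\omega(\xi_l).
\]

\smallskip\noindent{\bf Step 2: Dividing the symbol.}
We claim that
\begin{equation}\label{division}
M\Delta\chi=M_0+\ell_1M_1+\Phi M_2,
\end{equation}
where $M_1,M_2$ are admissible and the kernel of $M_0$ has $L^1$ norm $O(R^{-1})$.

Let $n=\iota_1+\iota_2$. If $n=0$, then $\xi_4-\xi_3=\iota_1\ell_1$, so $\Delta\chi$ is divisible by $\ell_1$.

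If $n=\pm2$, write $p_l=2\sinh\vartheta_l$. On $\{\ell_1=0\}$ we compute
\[
\omega(\xi_4)^2-\Big(\sum\iota_l\omega(\xi_l)\Big)^2=-16-8n\iota_3\cosh(\vartheta_1-\vartheta_3).
\]
Since $\Phi$ is Lipschitz, it follows that on the support of $M$
\[
|\Phi|+|\ell_1|\gtrsim R^{-1}\quad\text{if }n\iota_3=2,\qquad
|\Phi|+|\ell_1|\gtrsim R^{-3}\ell_2^2\quad\text{if }n\iota_3=-2 .
\]
In the first case we multiply $M\Delta\chi$ by $(\ell_1^2+\Phi^2)/(\ell_1^2+\Phi^2)$ and obtain \eqref{division} with $M_0=0$.

In the second case, since $\chi$ is even,
\[
\Delta\chi=\chi(p_3+2\ell_2-\ell_1)-\chi(p_3)=(2\ell_2-\ell_1)h,
\]
where $h$ is bounded with all its derivatives. Take $M_0=2\ell_2\chi(\ell_2/\mu)hM$. Its kernel has $L^1$ norm $\lesssim\mu R^{C_2}$, with $C_2$ independent of $\mu$. We choose $\mu=R^{-C_2-1}$. On the rest of $2\ell_2hM$ we have $|\ell_2|\geq\mu/2$, and we divide as in the first case.

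\smallskip\noindent{\bf Step 3: Bounding the three terms.}
The term $M_0$ contributes
\[
\tau R^{-1}\sup\|W\|_{L^\infty}^2\|V\|\lesssim\delta^3\tau^{2\eta-\theta}.
\]

Next, $\ell_1M_1=(\omega'(p_1)-\omega'(p_2))M_1'$ with $M_1'$ admissible. The multiplier $t\omega'(p_l)$ maps $W^{\iota_l}$ to $xW^{\iota_l}-(JW)^{\iota_l}$. By \eqref{xcomm} the two terms containing $x$ cancel, up to derivatives of $M_1'$. So this part is bounded in $L^2$ by
\[
R^Ct^{-1}(\|JW\|+\|W\|)\|W\|_{L^\infty}\|V\|\lesssim R^C\delta^3\tau^{-3/2+4\eta}.
\]

Finally let $X=T_{M_2}(W^{\iota_1},W^{\iota_2},V^{\iota_3})$, so that $\|X\|\lesssim R^C\delta^3\tau^{-1+2\eta}$. We have
\[
\|(\partial_t+i\Lambda)W\|_{L^\infty}\lesssim\delta^2\tau^{-3/2+4\eta},\qquad\|(\partial_t+i\Lambda)V\|\lesssim\delta^2\tau^{-1/2+2\eta},
\]
by \eqref{table}, \eqref{eqV} and \eqref{Sloc}. Therefore
\[
iH_q^lT_{\Phi M_2}(W^{\iota_1},W^{\iota_2},V^{\iota_3})=(\partial_t+i\Lambda)(H_q^lX)+O_{L^2}(R^C\delta^3\tau^{-3/2+6\eta}).
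\]
The error includes $[\partial_t+i\Lambda,H_q^l]X$, which is localized and is estimated by \eqref{rough}. After multiplication by $e^{it\Lambda}$, the first term is a total derivative.

Altogether the integral is $O(\delta^3\tau^{2\eta-\theta}+R^C\delta^3\tau^{-1/2+6\eta})$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}(a)]
{\bf Step 1: Bounding $W$.}
By \eqref{table}, $\|W\|\lesssim d+\delta^2t^\eta$. Apply Lemma \ref{smooth} to $\partial_x^NW$, with $F_0=i\partial_x^{N-1}S$ and $F_1=i\partial_x^N(\C+E)$. Since $t^{-3/4+3\eta}\in L^2(1,\infty)$, we get $\|W\|_{H^N}\lesssim d+\delta^2t^\eta$.

\smallskip\noindent{\bf Step 2: Bounding $V$.}
Write $V=V_1+V_2$, where $(\partial_t+i\Lambda)V_1=it\partial_xS$ and $V_1(1)=0$. Lemma \ref{smooth} and \eqref{Sloc} give $\|V_1\|\lesssim\delta^2t^{2\eta}$. Integrating \eqref{eqV} directly gives $\|V_2\|\lesssim d+\delta^2t^{2\eta}$.

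\smallskip\noindent{\bf Step 3: Bounding $\chi(D)V_1$.}
On the support of $\chi$ we have $2\leq\omega\leq\sqrt5$. So we may define
\[
\Gamma=\sum_{n\in\{0,\pm2\}}t\mu_n(\Lambda-2n)^{-1}\chi(D)\partial_xg^n_q,\qquad\|\Gamma\|\lesssim\delta^2 .
\]
By Lemma \ref{local}, $|\dot\mu_n+2in\mu_n|\lesssim\delta^2t^{-7/4+3\eta}$. Together with \eqref{Sloc} this shows
\[
(\partial_t+i\Lambda)(\chi(D)V_1-\Gamma)=\partial_xF_0,\qquad\|\jx F_0\|_{H^1}\lesssim\delta^2t^{-11/20+\eta}.
\]
The right-hand side is square integrable in time. Hence $\|\chi(D)V_1\|\lesssim\delta^2$.

\smallskip\noindent{\bf Step 4: Bounding $\chi(D)V_2$.}
In \eqref{eqV}, write $\chi(D)\N V=\N\chi(D)V+[\chi(D),\N]V$. The first term is $O(\delta^3t^{-1+\eta})$ in $L^2$. For the second we sum Lemma \ref{comm} over dyadic $\tau$. Thus $\|\chi(D)V_2\|\lesssim d+\delta^2t^\eta$.
\end{proof}

\section{Asymptotic behavior of the profile}

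Fix $\chi_0\in C_c^\infty(-\frac12,\frac12)$ with integral one, and let
\[
A(t,\xi)=\int\hat f(t,\xi+p/\sqrt t)\chi_0(p)\,dp .
\]
With $s=(x-t\omega'(\xi))/\sqrt t$ and $\varphi=\xi x-t\omega(\xi)$, we have $A=\int We^{-i\varphi}\Psi(s)\,dx$, where
\[
\Psi(s)=\frac1{\sqrt{2\pi}}\int e^{-isp+iP(p)}\chi_0(p)\,dp,\qquad
P(p)=t\big(\omega(\xi+p/\sqrt t)-\omega(\xi)\big)-\sqrt t\,\omega'(\xi)p .
\]
The function $\Psi$ is Schwartz, uniformly in $t$ and $\xi$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{Af}
|A-\hat f|+t\Big|\partial_tA-i\int Ge^{-i\varphi}\Psi(s)\,dx\Big|\lesssim t^{-1/4}\|\partial_\xi\hat f\|_{L^2([\xi-1/2,\xi+1/2])}.
\end{equation}

\begin{lemma}\label{ODE}
For $|\xi|\leq t^\theta/2$,
\begin{equation}\label{Aeq}
\partial_tA=\frac{i\kappa(\xi)}t|A|^2A+O(\e_*t^{-9/8}),\qquad\kappa(\xi)=\frac{3\omega(\xi)^2}{4(1+\xi^2)}.
\end{equation}
Moreover $|\partial_tA(t,0)|\lesssim(\X_1+\delta^2)t^{-5/4+\eta}$.
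\end{lemma}

\begin{proof}
By \eqref{table}, $S$ and $E$ contribute $O(\delta^2t^{-3/2+4\eta})$ to the integral in \eqref{Af}. Let $R=t^\theta$. As before, we may replace $W$ by $W_R=\chi(D/R)W$ in $\C$, and take the symbols admissible. Put
\[
\beta=\frac{e^{-i\pi/4}\hat f(t,\xi)}{\sqrt{t\omega''(\xi)}},\qquad\tilde\varphi=\varphi+\frac{s^2}{2\omega''(\xi)}.
\]
By \eqref{stat2} and \eqref{fH1},
\begin{equation}\label{freeze}
W_R(t,x-y)=\beta e^{i\tilde\varphi}e^{-i\xi y}+O\big(R^C\delta t^{-3/4+2\eta}\langle s\rangle^3\langle y\rangle^3\big).
\end{equation}
Also, $|\hat f(t,\xi)|\leq|\hat f(t,0)|+|\xi|^{1/2}\|\partial_\xi\hat f\|$. Hence
\begin{equation}\label{beta}
|\beta|\lesssim R^C\delta t^{-1/2+2\eta}\min\big(1,t^{-1/4}\langle\xi\sqrt t\rangle^{1/2}\big).
\end{equation}

If $\xi=0$, these bounds show that $\C$ contributes $O(R^C\delta^3t^{-7/4+6\eta})$. With \eqref{Af} and \eqref{fH1}, this proves the last assertion.

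For general $\xi$, we insert \eqref{freeze} in the kernel representation of $T_m$:
\[
T_m(W_R^{\iota_1},W_R^{\iota_2},W_R^{\iota_3})=m(\iota_1\xi,\iota_2\xi,\iota_3\xi)\prod_l(\beta e^{i\tilde\varphi})^{\iota_l}+O\big(R^C\delta^3t^{-7/4+6\eta}\langle s\rangle^3\big).
\]
Since $dx=\sqrt t\,ds$, the error contributes $O(R^C\delta^3t^{-5/4+6\eta})$. By \eqref{beta}, two further simplifications cost no more than this.

First, $H_q(x)=\sgn\xi+O(R^C\langle s\rangle\langle\xi\sqrt t\rangle^{-1})$, so we may replace $H_q$ by $\sgn\xi$. Second, if $n=\iota_1+\iota_2+\iota_3\neq1$, the integrand contains the factor $e^{i(n-1)\xi\sqrt t\,s}$. An integration by parts in $s$ then gains $R^C\langle\xi\sqrt t\rangle^{-1}$, so these terms may be dropped.

By Lemma \ref{NF}(iv), what is left is
\[
\frac{3i|\beta|^2}{\omega(1+\xi^2)}\int\beta e^{i\tilde\varphi}e^{-i\varphi}\Psi(s)\,dx .
\]
By \eqref{freeze}, the last integral is $A+O(R^C\delta t^{-1/4+2\eta})$. Since $\omega''=4/\omega^3$, we obtain \eqref{Aeq} from \eqref{Af}.
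\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}(b)]
We first show that
\begin{equation}\label{fsup}
\langle\xi\rangle^{K+2}|\hat f(t,\xi)|\lesssim\e_* .
\end{equation}
Sobolev's inequality on $[\xi,\xi+1]$ gives $|\hat f(t,\xi)|^2\lesssim\e_*^2\langle\xi\rangle^{-N}t^{3\eta}$. This proves \eqref{fsup} for $t\leq t_\xi:=\max(1,|2\xi|^{1/\theta})$. For $t\geq t_\xi$ we use \eqref{Aeq}. Since $\kappa$ is real, $|A|$ changes only through the error term. The factor $\langle\xi\rangle^{K+2}\lesssim t^{(K+2)\theta}$ is harmless there and in \eqref{Af}.

Now apply \eqref{stat1} to the derivatives of $W_R$, with $R=t^\theta$, and use the $H^N$ bound for $W-W_R$. This gives $\|W\|_{W^{K,\infty}}\lesssim\e_*t^{-1/2}$. Lemma \ref{NF}(iii) and \eqref{table} then give
\begin{equation}\label{Usharp}
\|U\|_{W^{k+K_0,\infty}}\lesssim\e_*t^{-1/2},\qquad\|U\|_{H^N}\lesssim\e_*t^\eta .
\end{equation}
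The local bound on $U$ is contained in \eqref{Uloc}. Finally, Lemma \ref{NF}(iii), \eqref{Zcomm} and \eqref{Zterms} give
\[
\|ZU\|\lesssim\|V\|+\|\partial_tW\|+t\|W\|_{\loc,1}+t|z|+|\dot z|+\delta^2\lesssim\e_*t^{1/4+\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}(d)]
The bounds \eqref{decay} follow from \eqref{Usharp} and the definition of $\X$. By \eqref{Aeq}, $|A|$ has a limit, reached at the rate $\delta t^{-1/8}$. Removing the corresponding phase from $A$ leaves an integrable derivative. So there is $f_\infty$, satisfying \eqref{fsup}, such that
\[
\hat f(t,\xi)=f_\infty(\xi)e^{i\kappa(\xi)|f_\infty(\xi)|^2\log t}+O(\delta t^{-1/8}),\qquad|\xi|\leq t^\theta/2 .
\]
By Lemma \ref{NF}(iii), $u=\Re\Lambda^{-1}\mathcal PW+O(\delta t^{-3/4+2\eta})$ uniformly in $x$. With the same error, we may move $H_q$ to the left and replace it by $\sgn x$. Applying \eqref{stat1} gives \eqref{asy}, with $c=\theta$ and
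\[
b(v)=\frac{e^{-i\pi/4}(2-\xi^2-3i|\xi|)}{2\omega(\xi)(1+\xi^2)\sqrt{\omega''(\xi)}}f_\infty(\xi),\qquad\omega'(\xi)=v .
\]
Indeed $\kappa|f_\infty|^2=12\omega^{-1}|b|^2=6\sqrt{1-v^2}\,|b|^2$. The frequencies $|\xi|\geq t^\theta/2$ are part of the error, by \eqref{fsup}.
\end{proof}

\section{Estimating the discrete components}\label{secdisc}

We conclude the proof of Proposition \ref{apriori} by establishing (c). Thus $\Xi(T)=0$.

\smallskip\noindent{\bf Step 1: Bounding $\hat f(t,0)$.}
Integrate the last bound of Lemma \ref{ODE} from $t$ to $T$, and use \eqref{Af} at both endpoints. This gives
\[
|\hat f(t,0)|\lesssim(\X_1+\delta^2)t^{-1/4+\eta}.
\]
At $t_1=\min(T,\delta^{-1/2})$ we therefore have $|\hat f(t_1,0)|\lesssim\delta^{11/10}$. Since $|\partial_t\hat f|\lesssim\|\jx G\|\lesssim\delta^2t^\eta$, also $|\hat f(1,0)|\lesssim\delta^{11/10}$.

\smallskip\noindent{\bf Step 2: Bounding $z$.}
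Let $e_0=|\zeta|+|z|+\varrho\lesssim\delta t^{-3/4+\eta}$. Substituting \eqref{Uloc} in \eqref{eqz} gives
\[
\dot z+i\sqrt3z=\sum_\mu c_\mu\mu+O(e_0\varrho).
\]
Here $\mu$ runs over the quadratic monomials in $\zeta,\bar\zeta,z,\bar z$, and the $c_\mu$ are constants. Each monomial satisfies $\dot\mu+i\Omega_\mu\mu=O(e_0\varrho)$, with
\[
\Omega_\mu\in\{0,\ \pm4,\ \pm2\sqrt3,\ \pm2\pm\sqrt3\}.
\]
None of these frequencies equals $\sqrt3$. Integrating by parts in time,
\begin{equation}\label{zback}
|z(t)|\lesssim|z(T)|+e_0(t)^2+e_0(T)^2+\int_t^Te_0\varrho\,dt'.
\end{equation}
By \eqref{rhoint} we get $|z(t)|\lesssim\delta^2t^{-7/8+\eta}$.

\smallskip\noindent{\bf Step 3: Bounding $\dot q$.}
The quadratic term in \eqref{eqq} decays too slowly, but it is a total derivative. Let
\[
\mathcal A=\D^*(1-\partial_x^2)^{-1}\Lambda^{-2}\partial_x\D,\qquad\mathcal K=\mathcal A-\partial_x .
\]
The operator $\mathcal A$ is skew-adjoint and commutes with $L$, by \eqref{darboux}. If $H$ is replaced by $\pm1$, it becomes $\partial_x$. Hence $\mathcal K_qg$ is a sum of near terms in $\Lambda g$, and $|(\mathcal K_qg,h)|\lesssim\|g\|_{\loc,j}\|h\|_{\loc,j}$. The same bound holds for $[\partial_x,\mathcal K_q]$. Moreover
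\[
(\mathcal K_qu_t,u_t)=0,\qquad-(\mathcal K_qu,L_qu)=(\partial_xu,L_qu)=-(6H_qu^2,H_q').
\]
Define
\[
p=\tfrac43\dot q-2\dot q(u,H_q'')+(\mathcal K_qu,u_t).
\]
By \eqref{equ} and \eqref{eqq}, all quadratic terms cancel in $\dot p$. So \eqref{rough} gives $|\dot p|\lesssim\delta^3t^{-9/4+6\eta}$. Since $\dot q(T)=0$, integrating from $T$ gives $|\dot q(t)|\lesssim\delta^2t^{-5/4+6\eta}$.

\smallskip
The three steps prove (c). The proofs of Proposition \ref{apriori} and Theorem \ref{main} are complete. \hfill$\Box$

\section{Odd perturbations}

In this section $\phi$ is odd, so $q=0$, $\zeta=0$ and $\hat f(t,0)=0$. We first show that decay like $t^{-1/2}$ with a small constant forces the internal mode to decay much faster.

\begin{lemma}\label{cone}
Let $k$ be large. If $d\leq\delta$ and $\|(u,u_t)\|_{W^{k,\infty}}\leq\delta t^{-1/2}$ for all $t\geq1$, then $|z|\lesssim\delta t^{-1+\eta}$.
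\end{lemma}

\begin{proof}
We do not assume the bounds of Proposition \ref{apriori} here. We use the second inequality of Lemma \ref{multi} instead. One factor is placed in an $L^2$-based norm, and the others are $O(\delta t^{-1/2})$ by hypothesis. Orbital stability gives $\|U\|+\|W\|\lesssim\delta$. Let
\[
\mathfrak m(t)=\delta+\|V\|+t|z|,\qquad I_n=[2^n,2^{n+1}],\qquad\mathfrak m_n=\sup_{I_n}\mathfrak m .
\]

\smallskip\noindent{\bf Step 1: The radiation.}
By \eqref{dxW} and oddness,
\begin{equation}\label{Wodd}
\|W\|_{\loc,1}\lesssim t^{-1}\|\jx^{-1}V\|+\delta t^{-3/2}.
\end{equation}
In Lemma \ref{NF}(iii) we have $\|\mathcal R\|_{\loc,1}\lesssim\delta t^{-1/2}\|U\|_{\loc,1}$. Hence $\|U\|_{\loc,1}\lesssim\mathfrak m/t$. Applying $Z$ to the same identity, and absorbing the term $O(\delta t^{-1/2}\|ZU\|)$, gives $\|ZU\|\lesssim\mathfrak m$. The computation leading to \eqref{eqV} now gives
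\[
(\partial_t+i\Lambda)V=\partial_x(itS)+F_1,\qquad\|\jx tS\|_{H^1}\lesssim\delta t^{-1/2}\mathfrak m,\qquad\|F_1\|\lesssim\delta t^{-1}\mathfrak m .
\]
By Lemma \ref{smooth},
\begin{equation}\label{Vodd}
\begin{gathered}
\sup_{I_n}\|V\|\leq\|V(2^n)\|+C\delta\mathfrak m_n,\\
\|\jx^{-1}\Lambda^{-1}\partial_xV\|_{L^2(I_n;L^2)}+2^{-n/4}\|\jx^{-1}V\|_{L^2(I_n;L^2)}\lesssim\mathfrak m_n .
\end{gathered}
\end{equation}
Since $t|z|\lesssim\delta t^{1/2}$, induction on $n$ gives $\mathfrak m_n\lesssim\delta2^{n/2}$.

\smallskip\noindent{\bf Step 2: The internal mode.}
We claim that
\begin{equation}\label{zodd}
\big|e^{i\sqrt3t}z(t)-e^{i\sqrt3t'}z(t')\big|\lesssim\delta2^{-n}\mathfrak m_n,\qquad t,t'\in I_n .
\end{equation}
By \eqref{eqz} and Lemma \ref{NF}(iii), for a constant $c_1$ and a Schwartz function $g$,
\[
\dot z+i\sqrt3z=ic_1(\Re z)^2+i(\Re z)\Re(W,g)+O\big(\|W\|_{\loc,0}^2+\delta^2t^{-2}\mathfrak m\big).
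\]
The error has integral $O(\delta2^{-n}\mathfrak m_n)$ over $I_n$, by \eqref{Wodd}, \eqref{Vodd} and $\mathfrak m_n\lesssim\delta2^{n/2}$.

Split $W=\chi(D)W+(1-\chi(D))W$. Since $t\partial_xW=V-x\partial_tW$, there is a Schwartz function $\tilde g$ such that
\[
t\big((1-\chi(D))W,g\big)=\big(\Lambda^{-1}\partial_x(V-x\partial_tW),\tilde g\big).
\]
By \eqref{Vodd} this is $O(\mathfrak m_n)$ in $L^2(I_n)$, while $z$ is $O(\delta)$ in $L^2(I_n)$. So this part is acceptable.

The remaining terms are $z^\iota z^{\iota'}$ and $z^\iota(\chi(D)W,g)^{\iota'}$. Their phases are $\sqrt3(1-\iota-\iota')$ and $\sqrt3(1-\iota)-\iota'\omega(\xi)$. These do not vanish on the support of $\chi$, so we integrate by parts in time. The boundary terms are $O(\delta t^{-3/2}\mathfrak m)$. The new integrands are $O(\delta^2t^{-2}\mathfrak m)$, because $|\dot z+i\sqrt3z|+\|G\|_{\loc,0}\lesssim\delta t^{-3/2}\mathfrak m$. This proves \eqref{zodd}.

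\smallskip\noindent{\bf Step 3: A cone argument.}
Put $y_n=\delta+\|V(2^n)\|$ and $z_n=2^n|z(2^n)|$. By \eqref{Vodd} and \eqref{zodd}, we have $\mathfrak m_n\lesssim y_n+z_{n+1}$ and
\[
y_{n+1}\leq y_n+C\delta(y_n+z_{n+1}),\qquad2z_n\leq z_{n+1}+C\delta(y_n+z_{n+1}).
\]
If $z_n\geq y_n$ for some $n$, then $z_{n+1}\geq1.9z_n$ and $z_{n+1}\geq y_{n+1}$. Iterating contradicts $z_n\lesssim\delta2^{n/2}$. Hence $z_n<y_n$ for all $n$. It follows that $y_{n+1}\leq(1+C\delta)y_n$, and so $\mathfrak m\lesssim\delta t^{C\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
For existence, repeat the degree argument in the odd class, with parameters $(\alpha_1,\alpha_3)$ and the single condition $z(T)=0$. The solution obtained satisfies \eqref{decay} and \eqref{asy}. It satisfies \eqref{small} if $\e_0\ll\e_1$.

Now consider any solution with $|\alpha|\leq\e_1$ that satisfies \eqref{small}. Lemma \ref{cone} gives $|z|\lesssim\e_1t^{-1+\eta}$, so $\X_2\lesssim\e_1$. By Proposition \ref{apriori}(a), (b) and continuity, $\X(T)\leq\delta$ for all $T$, where $\delta$ is a large multiple of $\e_1$. Then $e_0\lesssim\delta t^{-1+2\eta}$. The inequality \eqref{zback} does not use $\Xi(T)=0$. Letting $T\to\infty$ in it gives $|z|\lesssim\delta^2t^{-9/8+2\eta}$. By \eqref{Uloc}, \eqref{rhoint} and H\"older's inequality,
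\begin{equation}\label{eint}
\int_\tau^{2\tau}\|U\|_{\loc,j}\,dt\lesssim\delta\tau^{-1/9},\qquad\tau\geq1 .
\end{equation}

Take two such solutions, distinguished by a prime, and set
\[
\Delta(t)=\|W-W'\|+|z-z'|,\qquad e(t)=\|U\|_{\loc,j}+\|U'\|_{\loc,j}.
\]
Lemma \ref{NF}(iii) gives $\|U-U'\|\lesssim\Delta$. We estimate differences by the second inequality of Lemma \ref{multi}, with the difference in $L^2$:
\[
\|G-G'\|\lesssim(\delta^2t^{-1}+e)\Delta,\qquad|(\partial_t+i\sqrt3)(z-z')|\lesssim e\Delta .
\]
Gronwall's lemma and \eqref{eint} give $\Delta(t)\lesssim t^{C\delta^2}\Delta(1)$. Since $z-z'\to0$ as $t\to\infty$,
\[
|z(1)-z'(1)|\lesssim\int_1^\infty e(t)\,t^{C\delta^2}dt\,\Delta(1)\lesssim\delta\Delta(1).
\]
Finally, $z(1)=(\sqrt3u_0+iu_1,Y)+\sqrt{2/3}\,(\sqrt3\alpha_1+i\alpha_3)$ and $\Delta(1)\lesssim\|U(1)-U'(1)\|$. For small $\delta$ we conclude that
\[
|\alpha-\alpha'|\lesssim\|(u_0-u_0',u_1-u_1')\|_{H^1\times L^2}.
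\]
This proves both uniqueness and the Lipschitz bound.
\end{proof}

\end{document}
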